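\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsfonts,amsthm}
\usepackage[margin=1.1in]{geometry}

\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\OM}{\Omega}
\newcommand{\ol}{\overline}
\newcommand{\del}{\partial}
\newcommand{\dba}{\overline{\partial}}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CR}{\mathcal{R}}
\newcommand{\CT}{\mathcal{T}}
\renewcommand{\i}{\mathrm{i}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\numberwithin{equation}{section}

\title[Non-rigidity of Riemannian billiards]{Non-rigidity of the length spectrum of Riemannian billiards in the disc}
\author{Claude}
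\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that no smooth Riemannian metric on the closed disc is determined by the lengths of its periodic billiard trajectories, even locally and within its conformal class. Every such metric deforms into families, with any number of parameters, of pairwise non-isometric metrics whose billiards are smoothly conjugate and have the same marked length spectrum. For the linearized problem, we show that the periodic broken ray transform has an infinite dimensional kernel for every metric on the disc, and that no other surface with boundary has this property. The deformations are generated by solutions of the transport equation with finitely many angular modes. They obey a nonlocal evolution equation with characteristic boundary, which we solve in $C^\infty$.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

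We study the question whether a Riemannian metric on a compact surface with boundary is determined by the lengths of its periodic billiard trajectories, also called periodic broken rays. These lengths govern the singularities of the wave trace \cite{GM79}, so the question arises in inverse spectral theory and in the study of the free oscillations of the Earth \cite{HIK}. In dynamics, it is the Riemannian form of the question whether a table is determined by the conjugacy class of its billiard map \cite{GM81,KS}. Within a conformal class, that is, for an unknown refractive index, the linearization is the periodic broken ray transform. The problem of its injectivity is raised in \cite{I15,IS}.

Most of the known results point to rigidity. Closed surfaces of negative curvature are determined by their marked length spectrum \cite{GK,croke,otal}. A simple metric on the disc is determined by its boundary distances \cite{PU}. For periodic rays, deformation rigidity holds among radial sound speeds, under some non-degeneracy conditions \cite{HIK}, and among axially symmetric Euclidean tables near the circle \cite{DKW}. The periodic broken ray transform is injective on the square \cite{I15}.

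The known failures of rigidity rely on special geometry. The transform has a kernel on the Euclidean disc \cite{I15}, and an infinite dimensional one for radial sound speeds \cite{HI}; both proofs use the rotational symmetry. Non-isometric metrics with conjugate geodesic flows occur among Zoll metrics \cite{besse}, and among the specially designed metrics in \cite{CK}. We know of no earlier answer for a general smooth table, for instance for the deformations of the refractive index in an arbitrary convex domain.

In this paper we settle the question for all metrics on the disc: none of them is rigid, and the non-uniqueness is infinite dimensional. No symmetry, convexity, analyticity, or property of the dynamics is assumed. We generate the deformations by Hamiltonians which are polynomial in the momentum. Their coefficients solve the usual system for the angular modes of the transport equation \cite{GK,bukhgeim}, and the law of reflection adds one Riemann--Hilbert condition for each mode. In the whole plane, the resulting evolution of the refractive index is known as the dispersionless Veselov--Novikov hierarchy \cite{krichever,KM}. Our contributions are its coupling with a reflecting boundary, the a priori estimates in Section \ref{sec:estimates}, which allow us to solve it for smooth data, and a bound on the number of first integrals, which shows that the deformations are not trivial.

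We close with an explicit example in the circular table.

\section{Statement of the main results}\label{sec:results}

Let $\OM$ be the unit disc and $\Gamma=\del\OM$. By the uniformization theorem, every smooth metric on the closed disc is isometric to $n|dz|^2$ for some positive $n\in C^\infty(\ol\OM)$. We refer to $n$ itself as a metric. The smooth, bounded, simply connected Euclidean domains are included, via the Riemann map.

We write $z=x+\i y$ for points, $\xi=(p,q)$ for covectors, and $\zeta=p-\i q$. Let $\del=\frac12(\del_x-\i\del_y)$ and $\dba=\frac12(\del_x+\i\del_y)$. The unit cotangent bundle is $\Sigma_n=\{H=0\}\subset\ol\OM\times\BR^2$, where
\begin{align*}
H=p^2+q^2-n,\qquad \{H,W\}=2\xi\cdot\nabla W+\nabla n\cdot\del_\xi W .
\end{align*}
The geodesic vector field on $\Sigma_n$ is $X=\frac1{2n}\{H,\cdot\}$. With $\alpha=p\,dx+q\,dy$, it spans the kernel of $d\alpha$ on $\Sigma_n$, and $\alpha(X)=1$. For covectors over $\Gamma$, let $\CR$ be the reflection which reverses the normal component.

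A \emph{broken ray} is a finite sequence of orbit segments of $X$, in which consecutive segments are joined by $\CR$ over $\Gamma$. It is \emph{periodic} if it closes up, either directly or after a reflection. The \emph{periodic broken ray transform} is
\begin{align*}
I_nf(\gamma)=\int_\gamma f\,d\ell,\qquad f\in C^\infty(\ol\OM),
\end{align*}
where $\gamma$ runs over the periodic broken rays and $d\ell$ is the arc length. It is defined in the same way on any compact surface with boundary.

We say that $n_0$ and $n_1$ have \emph{conjugate billiards} if there are a smooth diffeomorphism $\Psi:\Sigma_{n_0}\to\Sigma_{n_1}$, which maps oriented geodesic orbits to oriented geodesic orbits, and $\beta\in C^\infty(\Sigma_{n_0})$, such that
\begin{align}\label{conjugacy}
\Psi^*\alpha=\alpha+d\beta,\qquad\text{and}\qquad \Psi\circ\CR=\CR\circ\Psi,\quad \beta\circ\CR=\beta\quad\text{over }\Gamma .
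\end{align}
Such a $\Psi$ is a bijection between broken rays, and it changes the length of each by the increment of $\beta$ between its ends. Thus it preserves the length of every periodic broken ray. Its restriction to the boundary conjugates the billiard maps. If the boundary is strictly convex and $\Psi$ is joined to the identity through such maps, then the rotation numbers, and hence the marked length spectrum, are preserved as well.

Throughout, $m$ is an odd positive integer. We seek functions $u=\re\,(u_1\zeta+u_3\zeta^3+\dots+u_m\zeta^m)$ whose modes $u_j\in C^\infty(\ol\OM)$ solve
\begin{subequations}\label{system}
\begin{align}
\dba u_m&=0,\label{system_top}\\
\dba u_{j-2}+n\,\del u_j+j\,u_j\,\del n&=0,&& j=3,5,\dots,m,\label{system_j}\\
\re(\ol z^{\,j}u_j)\big|_\Gamma&=0,&& j=1,3,\dots,m.\label{system_bc}
\end{align}
\end{subequations}
The next result, proved in Appendix \ref{app:conjugacy}, explains the role of this system.

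\begin{prop}\label{prop_reduction}
(i) Let $n$ be a metric and let \eqref{system} hold. Then $u\circ\CR=u$ over $\Gamma$, and
\begin{align}\label{transport}
Xu=f\quad\text{on }\Sigma_n,\qquad\text{where } f=\frac1n\re\del(nu_1).
\end{align}
In particular, $I_nf=0$.

(ii) Let $n>0$ and $u_1,\dots,u_m$ be smooth on $[0,1]\times\ol\OM$, solve \eqref{system} for each $t\in[0,1]$, and satisfy
\begin{align}\label{continuity}
\del_tn+2\re\del(nu_1)=0.
\end{align}
Then $n(0)$ and $n(t)$ have conjugate billiards, by maps $\Psi_t$ which are smooth in $t$, with $\Psi_0$ the identity.
\end{prop}

For $m=1$, the solutions of \eqref{system} are the M\"obius vector fields, and \eqref{continuity} only moves the metric by diffeomorphisms. This accounts for at most three dimensions in the kernel of $I_n$. Our first result concerns the linearized problem.

\begin{theorem}\label{Th_linear}
For every metric $n$ on $\ol\OM$ and every odd $m$, the functions $f$ in \eqref{transport} form a space of dimension at least $(m+1)(m+3)/4$. Hence $I_n$ has an infinite dimensional kernel. In contrast, every compact connected surface with non-empty boundary, other than the disc, carries a metric whose periodic broken ray transform is injective.
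\end{theorem}

Our main result concerns the nonlinear problem.

\begin{theorem}\label{Th_main}
Let $n_0$ be any metric on $\ol\OM$, and let $N\geq1$. Every $C^\infty$ neighborhood of $n_0$ contains a continuous $N$-parameter family of pairwise non-isometric metrics, all of whose billiards are conjugate to that of $n_0$. Each of them is joined to $n_0$ by a smooth path of metrics and of conjugacies, along which the length of every periodic broken ray stays constant.
\end{theorem}

The system \eqref{system} can be solved from the top mode down. By Appendix \ref{app:pompeiu}, the holomorphic functions which satisfy the $j$-th condition in \eqref{system_bc} form a real space $\CA_j$ of dimension $2j+1$, and $\dba$ has a right inverse $\CT_j$ which respects this condition. Therefore the solutions of \eqref{system} are
\begin{align}\label{sweep}
u_m=a_m,\qquad u_{j-2}=a_{j-2}-\CT_{j-2}\left(n\,\del u_j+j\,u_j\,\del n\right),
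\end{align}
in one-to-one correspondence with
\begin{align}\label{dimA}
\ba=\langle a_1,a_3,\dots,a_m\rangle\in\CA:=\CA_1\oplus\CA_3\oplus\dots\oplus\CA_m,\qquad \dim\CA=\frac{(m+1)(m+2)}2 .
\end{align}
For a fixed $\ba$, the equation \eqref{continuity} becomes
\begin{align}\label{evolution}
\del_tn=F(n,\ba),\qquad F(n,\ba):=-2\re\del(nu_1).
\end{align}
Note that \eqref{sweep} does not require $n>0$. The map $F$ is linear in $\ba$, and it is a continuous polynomial in $n$ from $H^{k+1}(\OM)$ to $H^k(\OM)$ for each $k\geq2$.

For polynomials in $\xi$, we write $\equiv$ for congruence modulo $H$. A direct computation gives
\begin{align}\label{bracket}
\{H,w\zeta^j\}=2\zeta^{j+1}\dba w+2\zeta^{j-1}(n\,\del w+j\,w\,\del n)+2H\zeta^{j-1}\del w .
\end{align}
Thus \eqref{system} implies the polynomial identity
\begin{align}\label{Lax}
F+\{H,u\}=HQ,\qquad Q=2\re\sum_j\zeta^{j-1}\del u_j .
\end{align}

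\section{A priori estimates for the evolution of the metric}\label{sec:estimates}

The right hand side of \eqref{evolution} is nonlocal and loses one derivative. Moreover, it transports along the boundary, so the equation does not determine the normal derivatives of $n$ from the tangential ones. As for hyperbolic systems with characteristic boundary \cite{chen}, we use norms in which a normal derivative counts twice.

Let $\BC_+=\{y\geq0\}$, and let $\kappa_\pm:\BC_+\to\ol\OM\setminus\{\pm1\}$ be M\"obius maps. In these two charts we represent $n$ and $F$ as densities, $n^\pm=|\kappa_\pm'|^2\,n\circ\kappa_\pm$, and we represent $u_j$ by $(\kappa_\pm')^{-j}u_j\circ\kappa_\pm$. The equations \eqref{system_top}, \eqref{system_j} and \eqref{Lax} keep their form. The condition \eqref{system_bc} says that $u_j$ is real on $y=0$, so that $u$ is even in $q$ there. We omit the superscripts when working in a chart. A \emph{rectangle} is a set $[-L,L]\times[0,L]$.

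A \emph{monomial} is an operator $D=\del_x^a(y\del_y)^b\del_y^k$. Its \emph{weight} is $|D|=a+b+2k$, and it is \emph{tangential} if $k=0$. Fix a real $\chi\in C_c^\infty(\BC_+)$ such that the two sets $\kappa_\pm(\{\chi\neq0\})$ cover $\ol\OM$, and define
\begin{align*}
(f,h)_s=\sum_\pm\sum_{|D|\leq s}\re\int_{\BC_+}\chi^2\,Df^\pm\,\ol{Dh^\pm}\,dx\,dy,\qquad \|f\|_s^2=(f,f)_s .
\end{align*}
Let $H^s_*$ be the completion of $C^\infty(\ol\OM;\BR)$ in this norm. We will often use
\begin{align}\label{commute}
\del_y(y\del_y)=(y\del_y+1)\del_y,\qquad y\,(y\del_y)=(y\del_y-1)\,y .
\end{align}
By \eqref{commute}, a product of $l$ vector fields tangent to the boundary and $k$ arbitrary vector fields is a combination, with smooth coefficients, of monomials of weight at most $l+2k$. Also, taking the commutator with a tangent field does not raise the weight. Consequently, $\|f\|_s$ controls the $L^2$ norm of $Df^\pm$, $|D|\leq s$, on every rectangle, and $H^s(\OM)\subset H^s_*\subset H^{[s/2]}(\OM)$. By Rellich's theorem, the inclusion $H^s_*\subset H^{s-2}_*$ is compact.

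We start with the $L^2$ inequality which compensates for the loss of one derivative. Norms of polynomials in $\xi$ are those of their coefficients.

\begin{lemma}\label{lem_L2}
Let $n,\nu,\phi$ be smooth real functions on $\BC_+$, and let $U,W,R$ be real polynomials in $\xi$, of degree at most $m+1$, with smooth coefficients. Assume that $U$ and $W$ are odd in $\xi$, that they are even in $q$ on $y=0$, and that
\begin{align}\label{linearized}
\phi+\{H,W\}+\nabla\nu\cdot\del_\xi U\equiv R .
\end{align}
Let $K$ be a rectangle which is a neighborhood in $\BC_+$ of the support of $\chi$. Then
\begin{align*}
\Big|\int_{\BC_+}\chi^2\phi\,\nu\Big|\leq C\mathcal E^2,\qquad \mathcal E=\|\nu\|_{L^2(K)}+\|W\|_{L^2(K)}+\|R\|_{L^2(K)},
\end{align*}
where $C$ depends only on $m,\chi,K$ and a bound for the $C^1(K)$ norms of $n$ and $U$.
\end{lemma}

\begin{proof}
Replace $\phi,W,\nu$ by $\chi\phi,\chi W,\chi\nu$. Then \eqref{linearized} holds with $R$ replaced by
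\[
\chi R+2(\xi\cdot\nabla\chi)W+\nu\,\nabla\chi\cdot\del_\xi U .
\]
We may now cut off $n$ and $U$ away from the support of $\chi$. Extend all the functions to $\BC$ by the symmetry $(y,q)\mapsto(-y,-q)$. By the evenness assumption, $n,\nu,U,W$ become Lipschitz functions of compact support, and \eqref{linearized} holds almost everywhere. It suffices to bound $\int_\BC\phi\nu$.

Replacing $\zeta\ol\zeta$ by $n$ reduces a polynomial, modulo $H$, to a unique harmonic one. Write
\begin{align*}
W\equiv\re\sum_{j\ \mathrm{odd}}w_j\zeta^j,\qquad \nabla\nu\cdot\del_\xi U\equiv\re\sum_{j\ \mathrm{even}}(e_j\del\nu+e'_j\dba\nu)\zeta^j .
\end{align*}
Here $w_j\in H^1(\BC)$, $w_j=0$ for $j>m$, and $e_j,e_j'$ are bounded by $C$ in $W^{1,\infty}$. Let $\simeq$ denote equality up to a term of $L^2$ norm at most $C\mathcal E$. By \eqref{bracket} and \eqref{linearized},
\begin{equation}\label{modes}
\begin{aligned}
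2\dba w_{j-1}&\simeq-2n\,\del w_{j+1}-e_j\del\nu-e_j'\dba\nu,\qquad j=2,4,\dots,m+1,\\
\phi&\simeq-\re\big(2n\,\del w_1+e_0\del\nu+e_0'\dba\nu\big).
\end{aligned}
\end{equation}

Let $S$ be the Beurling transform, the unitary Fourier multiplier with $S\dba=\del$. For $l\in\BZ$, set $\nu_l=S^l\nu\in H^1(\BC)$, so that $\|\nu_l\|_{L^2}=\|\nu\|_{L^2}$ and $\del\nu_l=\dba\nu_{l+1}$. Call a function \emph{admissible} if it is $\simeq$ to a finite sum $\sum c_l\,\del\nu_l$, with the $c_l$ bounded by $C$ in $W^{1,\infty}$. Both $\del\nu$ and $\dba\nu$ are admissible.

Suppose that $w\in H^1(\BC)$ and $\dba w\simeq\sum c_l\del\nu_l$. Then $v=w-\sum c_l\nu_{l+1}$ satisfies $\dba v\simeq0$. Since $\|\del v\|_{L^2}=\|\dba v\|_{L^2}$, it follows that $\del w\simeq\sum c_l\del\nu_{l+1}$ is admissible. A descending induction in \eqref{modes} now shows that each $\del w_j$ is admissible. Hence $\phi$ is the real part of an admissible function.

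It remains to bound $J(0,l)$, where $J(k,l)=\int_\BC c\,\nu_k\,\del\nu_l$ and $c\in W^{1,\infty}$. Up to errors $O(\|c\|_{W^{1,\infty}}\|\nu\|_{L^2}^2)$, integration by parts gives $J(k,l)=-J(l,k)$, and also
\begin{align*}
J(k,l)=\int c\,\nu_k\,\dba\nu_{l+1}=-\int c\,\nu_{l+1}\,\del\nu_{k-1}=J(k-1,l+1).
\end{align*}
Up to the same errors, $J(0,l)=J(l,0)=-J(0,l)$. This proves the lemma.
\end{proof}

\begin{cor}\label{cor_L2}
For real $n,\nu\in H^3(\OM)$,
\begin{align*}
\big|\big(d_nF(n,\ba)\nu,\nu\big)_0\big|\leq C|\ba|\,\|\nu\|_0^2,
\end{align*}
where $C$ depends only on $m$ and a bound for $\|n\|_{H^3}$.
\end{cor}

\begin{proof}
We may assume that $n,\nu$ are smooth and $|\ba|=1$. By \eqref{sweep}, $n$ and the $u_j$ are bounded in $H^3\subset C^1$. Let $w_j$ be the derivative of $u_j$ with respect to $n$ in the direction $\nu$. Then $w_m=0$, each $w_j$ satisfies \eqref{system_bc}, and
\begin{align*}
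w_{j-2}=-\CT_{j-2}\Big(\del(nw_j+j\nu u_j)+(j-1)(w_j\del n-\nu\,\del u_j)\Big).
\end{align*}
Proposition \ref{prop_pompeiu} and induction give $\|w_j\|_{L^2}\leq C\|\nu\|_{L^2}$. Differentiating \eqref{Lax} in each chart, we obtain \eqref{linearized} with $\phi=d_nF(n,\ba)\nu$, $U=u$, $W=\re\sum w_j\zeta^j$ and $R=-\nu Q$. Lemma \ref{lem_L2} applies.
\end{proof}

We turn to the higher order estimates. Until the end of the proof of Theorem \ref{Th_energy}, let $s\geq21$, let $n$ be smooth and real, let $|\ba|\leq1$, and set $\Lambda=1+\|n\|_s$. The notation $A\lesssim B$ means $A\leq CB$, where $C$ depends only on $m$, $s$, the rectangle in use, and a bound for $\|n\|_{s-2}$.

For a function $f$ in a chart, built from $n$ and $\ba$, we write $f\in\CO_r$ if, on every rectangle,
\begin{align*}
\|Df\|_{L^2}\lesssim\Lambda\quad\text{for }|D|\leq r,\qquad\text{and}\qquad\|Df\|_{L^2}\lesssim1\quad\text{for }|D|\leq r-2 .
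\end{align*}
Thus $n\in\CO_s$. Suppose that $f_i\in\CO_{r_i}$ with $r_i\geq s-2$, and that $|D_i|\leq r_i$, for $i=1,2$. Then
\begin{align}\label{product}
\|D_1f_1\,D_2f_2\|_{L^2}\lesssim\Lambda\qquad\text{if }|D_1|+|D_2|\leq s+2,
\end{align}
and $\Lambda$ may be replaced by $1$ if both $|D_i|\leq r_i-2$. Indeed, one of the weights is at most $\frac s2+1$. Since $\frac s2+5\leq s-4$, that factor is $\lesssim1$ in $H^2\subset L^\infty$. In particular, $\CO_r$ is closed under products for $s-2\leq r\leq s$.

\begin{prop}\label{prop_modes}
The modes defined in \eqref{sweep} satisfy $u_j\in\CO_s$.
\end{prop}

\begin{proof}
This is clear for $u_m$. Assume it for $w=u_j$, and let $v=u_{j-2}$. Set $\Lambda_r=1$ for $r\leq s-2$, and $\Lambda_r=\Lambda$ otherwise. We show by induction on $r\leq s$ that $\|v\|_r\lesssim\Lambda_r$. The case $r=0$ follows from \eqref{sweep}. Let $|D|=r\geq1$.

If $D=D'\del_y$, we use $\i\del_yv=2\dba v-\del_xv$. By \eqref{system_j} we have $\dba v\in\CO_{s-2}$, while $D'\del_x$ has weight $r-1$. Thus $\|\chi Dv\|_{L^2}\lesssim\Lambda_r$.

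If $D$ is tangential, it suffices to bound $V=D(\chi v)$. Extend functions from $\BC_+$ to $\BC$ by $f^e(\ol z)=\ol{f(z)}$. Let $f$ be smooth and supported in a fixed rectangle. The extension commutes with $\del_x$ and $y\del_y$ in the sense of distributions. If $f$ is real on $y=0$, it also commutes with $\del$ and $\dba$. In each of these cases, the extension of the derivative has $H^{-1}(\BC)$ norm $\lesssim\|f\|_{L^2}$. Note that tangential monomials preserve the property of being real on $y=0$, and that $n,v,w,\chi$ have this property.

Let $\delta$ stand for either $\del$ or $\dba$. By \eqref{commute} and $\i\del_y=\dba-\del$, the commutator of $\delta$ with a tangential monomial is a real linear combination of operators $\delta D'$, with $D'$ tangential of lower weight. Hence, by \eqref{system_j}, $\dba V$ is a real linear combination of terms
\begin{align*}
\delta D'(\chi v),\qquad D(v\,\dba\chi),\qquad D_1(\chi n)\,\delta D_2w,\qquad D_1(\chi w)\,\delta D_2n,
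\end{align*}
where all the monomials are tangential, $|D'|<r$, and $|D_1|+|D_2|\leq r$. The extensions of the first two have $H^{-1}$ norm $\lesssim\|v\|_{r-1}$. The last two have $L^2$ norm $\lesssim\Lambda_r$ if $|D_2|\leq|D_1|$, by \eqref{product}. If $|D_2|>|D_1|$, we write them in the form $f_1\delta f_2=\delta(f_1f_2)-f_2\,\delta f_1$. Here $f_1f_2$ is real on $y=0$, and both $f_1f_2$ and $f_2\delta f_1$ have $L^2$ norm $\lesssim\Lambda_r$.

Altogether, $\|\dba V^e\|_{H^{-1}}\lesssim\Lambda_r$. Since $V^e$ is supported in a fixed compact set, convolution with the Cauchy kernel yields $\|V\|_{L^2}\lesssim\Lambda_r$.
\end{proof}

The normal derivatives of the $u_j$ are only in $\CO_{s-2}$, which is too weak for our purpose. We gain one unit of weight by reducing $u$ modulo $H$ in a different way. Replacing $q^2$ by $n-p^2$ gives
\begin{align*}
u\equiv U:=E+qO,\qquad E=\sum_{l=0}^{(m-1)/2}E_l\,p^{2l+1},\qquad O=\sum_{l=0}^{(m-1)/2}O_l\,p^{2l}.
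\end{align*}
The coefficients are polynomials in $n$, $\re u_j$ and $\im u_j$, so they belong to $\CO_s$. Moreover, $O=0$ on $y=0$. Since $F+\{H,U\}\equiv0$, the parts which are odd and even in $q$ satisfy
\begin{subequations}
\begin{align}
2E_y&=-2pO_x-n_xO_p,\label{odd_part}\\
2(p^2-n)O_y&=F+2pE_x+n_xE_p+n_yO.\label{even_part}
\end{align}
\end{subequations}
Equivalently,
\begin{align}\label{Lax2}
F+2pU_x+2qU_y+n_xU_p+n_yO=2HO_y .
\end{align}

\begin{prop}\label{prop_gain}
The coefficients of $E_y$, $O_y$ and $O/y$, and the function $F$, belong to $\CO_{s-1}$.
\end{prop}

\begin{proof}
For $E_y$ this follows from \eqref{odd_part}. Next,
\[
O_l(x,y)/y=\int_0^1(\del_yO_l)(x,\lambda y)\,d\lambda .
\]
Applying a monomial under the integral only produces a factor $\lambda^k$, and the dilation has $L^2$ norm at most $\lambda^{-1/2}$. Thus $\del_yO_l\in\CO_{s-1}$ implies $O_l/y\in\CO_{s-1}$. The coefficient of $p^{2l+2}$ in \eqref{even_part} reads
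\begin{align*}
2\del_yO_l=2n\,\del_yO_{l+1}+(y\del_yn)\,\frac{O_{l+1}}y+2\del_xE_l+(2l+3)n_xE_{l+1},
\end{align*}
so a descending induction on $l$ gives the claims for $O$. Finally, setting $p^2=n$ in \eqref{even_part} yields
\begin{align}\label{F_tangential}
F=-Bn-2\sum_ln^{l+1}\del_xE_l,\qquad B=b_1\del_x+b_2\,y\del_y,
\end{align}
where $b_1=\sum(2l+1)n^lE_l\in\CO_s$ and $b_2=\sum n^lO_l/y\in\CO_{s-1}$. Hence $F\in\CO_{s-1}$.
\end{proof}

We can now prove the main estimate.

\begin{theorem}\label{Th_energy}
Let $s\geq21$. For every real $n\in C^\infty(\ol\OM)$ and $\ba\in\CA$,
\begin{align}\label{energy}
\|F(n,\ba)\|_{s-1}\leq C|\ba|\,(1+\|n\|_s),\qquad \big|\big(F(n,\ba),n\big)_s\big|\leq C|\ba|\,(1+\|n\|_s)^2,
\end{align}
where $C$ depends only on $m$, $s$ and a bound for $\|n\|_{s-2}$.
\end{theorem}

\begin{proof}
By linearity we take $|\ba|=1$. The first estimate is in Proposition \ref{prop_gain}. For the second, it remains to show that $|\int\chi^2\,DF\,Dn|\lesssim\Lambda^2$ when $|D|=s$.

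Case 1: $D=D'\del_y$. By \eqref{F_tangential},
\begin{align*}
F_y+Bn_y=-(\del_yb_1)\,n_x-\del_y(yb_2)\,n_y-2\sum_l\del_y\big(n^{l+1}\del_xE_l\big).
\end{align*}
Since $b_1,yb_2\in\CO_s$ and $\del_yE_l\in\CO_{s-1}$, the right hand side is in $\CO_{s-2}$. The commutator $[D',B]n_y$ is a linear combination of terms $D_1b_i\,D_2n_y$ with $|D_1|,|D_2|\leq s-2$ and $|D_1|+|D_2|\leq s-1$. By \eqref{product}, it follows that $\|DF+B\,Dn\|_{L^2}\lesssim\Lambda$. As $B$ is tangent to the boundary,
\begin{align*}
\Big|\int\chi^2(B\,Dn)\,Dn\Big|=\frac12\Big|\int\operatorname{div}(\chi^2B)\,(Dn)^2\Big|\lesssim\Lambda^2 .
\end{align*}

Case 2: $D$ is tangential. Apply $D$ to \eqref{Lax2}, and set $\phi=DF$, $\nu=Dn$ and $W=DU$. Note that $W$ is even in $q$ on $y=0$. By Leibniz's rule and \eqref{commute}, the congruence \eqref{linearized} holds with $R$ a linear combination of the following terms, in which all the monomials are tangential and $|D_1|+|D_2|\leq s$:
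\begin{align*}
&q\,D_2U_y,\quad D_1n\,D_2O_y, &&\text{with }|D_2|\leq s-1,\\
&D_1n_x\,D_2U_p,\quad D_1n_y\,D_2O, &&\text{with }|D_1|,|D_2|\leq s-1 .
\end{align*}
The first three have $L^2$ norm $\lesssim\Lambda$, by Proposition \ref{prop_gain} and \eqref{product}. The last one equals $(yD_1\del_yn)(y^{-1}D_2O)$. By \eqref{commute}, its first factor is a combination of tangential derivatives of $n$ of weight at most $|D_1|+1$. Its second factor is a combination of tangential derivatives of $O/y$ of weight at most $|D_2|$. So \eqref{product} applies again, and $\|R\|_{L^2}\lesssim\Lambda$. Lemma \ref{lem_L2} completes the proof.
\end{proof}

The last result of this section will identify the limit of the Galerkin approximations.

\begin{lemma}\label{lem_test}
Let $s$ be odd. For each real $h\in C^\infty(\ol\OM)$, the functional $(\cdot,h)_s$ extends to a bounded functional $\ell_h$ on $H^{s-1}_*$, which depends continuously on $h$. If $d\in H^{s-1}_*$ and $\ell_h(d)=0$ for all such $h$, then $d=0$.
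\end{lemma}

\begin{proof}
Let the M\"obius group $G$ of the disc act by $T_gf=f\circ g^{-1}$, with generators $Z_1,Z_2,Z_3$. In each chart, $\del_x$ and $x\del_x+y\del_y$ are linear combinations of the $Z_i$. Since $s$ is odd, every monomial of weight $s$ begins with $\del_x$ or $y\del_y$. One integration by parts, which has no boundary term, gives
\begin{align}\label{ell_bound}
|(d,h)_s|\leq C\|d\|_{s-1}\Big(\|h\|_s+\sum_i\|Z_ih\|_s\Big).
\end{align}
This proves the first claim.

The $Z_i$ are tangent to $\Gamma$, so $|(Z_id,h)_s+(d,Z_ih)_s|\leq C\|d\|_s\|h\|_s$. We integrate this along one-parameter subgroups. For $g$ within a small distance $\epsilon$ of the identity, we find that $T_g$ is bounded on $H^s_*$ and
\begin{align*}
|(T_gd,T_gh)_s-(d,h)_s|\leq C\epsilon\|d\|_s\|h\|_s .
\end{align*}
Given $f\in L^2(\OM)$, let $h\in H_*^s$ be defined by $(d,h)_s=(d,f)_0$ for all $d\in H^s_*$. Then
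\begin{align*}
(T_gd,T_gh-h)_s=(d-T_gd,f)_0+O(\epsilon\|d\|_s)=O(\epsilon\|d\|_s),
\end{align*}
and therefore $\|T_gh-h\|_s\leq C\epsilon$.

Choose a smooth $\tilde h$ with $\|\tilde h-h\|_s\leq\epsilon$. Set $h_\epsilon=\int_G\varphi_\epsilon(g)T_g\tilde h\,dg$, where $\varphi_\epsilon$ is a standard mollifier of width $\epsilon$ on $G$. Then $h_\epsilon$ is smooth and $\|h_\epsilon-h\|_s\leq C\epsilon$. Moreover, $Z_ih_\epsilon=\int_G\psi(g)(T_g\tilde h-\tilde h)\,dg$, where $\psi$ is a derivative of $\varphi_\epsilon$, with mean zero and $L^1$ norm $O(1/\epsilon)$. Thus $\|Z_ih_\epsilon\|_s\leq C$.

By \eqref{ell_bound}, the functionals $\ell_{h_\epsilon}$ are uniformly bounded on $H^{s-1}_*$. They converge to $(\cdot,f)_0$ on the dense subspace $H^s_*$, and hence everywhere. If all the $\ell_h$ vanish at $d$, then $(d,f)_0=0$ for every $f$, so $d=0$.
\end{proof}

\section{Proof of Theorem \ref{Th_linear}: the linearized case}\label{sec:linear}

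The kernel of the map $\ba\mapsto f$ defined by \eqref{sweep} and \eqref{transport} consists of first integrals of the billiard. We show that it takes up less than half of the dimension of $\CA$.

\begin{prop}\label{prop_integrals}
For any metric $n$, the solutions of \eqref{system} with $Xu=0$ form a space of dimension at most $(m+1)^2/4$.
\end{prop}

\begin{proof}
Let $\tau$ be the arc length on $\Gamma$, and $\varphi$ the angle between $\xi$ and the tangent. Over $\Gamma$, the function $u$ is a trigonometric polynomial in $\varphi$ of degree at most $m$. It has only odd modes, and it is even in $\varphi$. Thus
\begin{align*}
u(\tau,\varphi)=\cos\varphi\sum_{k=0}^{(m-1)/2}h_k(\tau)\sin^{2k}\varphi .
\end{align*}
Fix an open arc $\Gamma_0$ on which the geodesic curvature vanishes either nowhere or everywhere.

If all the $h_k$ vanish on $\Gamma_0$, then so do all the $u_j$. The holomorphic function $u_m$ is then zero. Next, $u_{m-2}$ is holomorphic by \eqref{system_j}, so it is zero, and so on. Hence $u=0$.

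Let $\mathcal I_k$ be the space of solutions with $Xu=0$ and $h_0=\dots=h_{k-1}=0$ on $\Gamma_0$. We claim that the functions $h_k|_{\Gamma_0}$, for $u\in\mathcal I_k$, span a space of dimension at most $2k+1$. Summing over $0\leq k\leq(m-1)/2$ then proves the proposition.

Case 1: the curvature vanishes nowhere on $\Gamma_0$. Extend $n$ and the $u_j$ smoothly across $\Gamma$, so that $Xu$ vanishes to infinite order over $\Gamma$. Let $\rho(t)$ be the signed distance to $\Gamma$ along the geodesic with initial data $(\tau,\varphi)$. For small $\varphi$, the implicit function theorem applied to $\rho(t)/t$ gives a second intersection with $\Gamma$, at a positive or negative time $O(\varphi)$. Its data are smooth in $(\tau,\varphi)$, and
\begin{align*}
\tau'=\tau+c(\tau)\varphi+O(\varphi^2),\qquad \varphi'=-\varphi\big(1+e(\tau)\varphi+O(\varphi^2)\big),\qquad c\neq0 .
\end{align*}
The difference $u(\tau',\varphi')-u(\tau,\varphi)$ vanishes to infinite order at $\varphi=0$. For $u\in\mathcal I_k$, its coefficient of $\varphi^{2k+1}$ is $c\,h_k'+2k\,e\,h_k$. So $h_k$ lies in a one dimensional space.

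Case 2: $\Gamma_0$ is a geodesic. Use Fermi coordinates $(\tau,\rho)$, and let $K(\tau)$ be the Gaussian curvature on $\Gamma_0$. By the Jacobi equation,
\[
X=\del_\tau+\varphi\,\del_\rho-K\rho\,\del_\varphi,
\]
up to terms which raise the order of vanishing at $\rho=\varphi=0$. Let $u\in\mathcal I_k$, with $h_k$ not identically zero on $\Gamma_0$. Let $\sum_{l=0}^dP_l(\tau)\rho^l\varphi^{d-l}$ be the lowest homogeneous part of its Taylor series which is not identically zero on $\Gamma_0$. With $P_{-1}=P_{d+1}=0$, the equation $Xu=0$ gives
\begin{align}\label{jacobi}
P_l'+(l+1)P_{l+1}-(d-l+1)KP_{l-1}=0,\qquad 0\leq l\leq d .
\end{align}
If $P_0$ were identically zero, then so would be all the $P_l$. Hence $d=2k$ and $P_0=h_k$. The solutions of \eqref{jacobi} form a space of dimension $2k+1$, which proves the claim.
\end{proof}

By \eqref{dimA} and Proposition \ref{prop_integrals}, the map $\ba\mapsto f=-F(n,\ba)/(2n)$ has rank at least
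\begin{align}\label{rank}
\frac{(m+1)(m+2)}2-\frac{(m+1)^2}4=\frac{(m+1)(m+3)}4 .
\end{align}
Together with Proposition \ref{prop_reduction}(i), this proves the statements about the disc.

For the other surfaces we use reflection, as in \cite{I15}. Such a surface has non-positive Euler characteristic, so it carries a metric of constant curvature $0$ or $-1$ with geodesic boundary. Its double, or the oriented cover of the double, is a flat torus or a closed hyperbolic surface. The closed geodesics there project to periodic broken rays. Thus a function in the kernel lifts to a Lipschitz function with zero integral over every closed geodesic.

On the torus, each Fourier coefficient is a weighted average of such integrals, so the function vanishes. On a closed hyperbolic surface, a H\"older function with zero integral over every closed geodesic also vanishes. This is proved in \cite{GK} for smooth functions, and follows in general from Liv\v sic's theorem and \cite[Theorems 1.1 and 1.3]{guillarmou}. \qed

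\section{Proof of Theorem \ref{Th_main}: the nonlinear case}\label{sec:nonlinear}

We first solve \eqref{evolution}, and then count the isometry classes which it reaches.

\begin{prop}\label{prop_existence}
Let $n_0$ be a metric. There is $\epsilon>0$ such that, for $|\ba|<\epsilon$, the equation \eqref{evolution} has a positive solution $n_\ba\in C^\infty([0,1]\times\ol\OM)$ with $n_\ba(0)=n_0$. For every $k$,
\begin{align}\label{closeness}
\|n_\ba(t)-n_0\|_{H^k}\leq C_k|\ba|,\qquad 0\leq t\leq1 .
\end{align}
The map $\ba\mapsto n_\ba(1)$ is continuous into $C^\infty(\ol\OM)$ and of class $C^1$ into $L^2(\OM)$. Its derivative at $\ba=0$ is $F(n_0,\cdot)$.
\end{prop}

\subsection{The construction of the deformations}

We prove Proposition \ref{prop_existence} in three steps. Note first that solutions which are bounded in $H^3(\OM)$ are unique, by Corollary \ref{cor_L2} and Gronwall's inequality.

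\medskip\noindent\underline{Step I (Existence).} We use the Galerkin method in the form of \cite{KL}. Let $s\geq21$ be odd. Choose increasing finite dimensional spaces $V_k\ni n_0$, whose union is dense in $C^\infty(\ol\OM;\BR)$. Let $\Pi_k$ be the orthogonal projection of $H^s_*$ onto $V_k$, and solve
\begin{align*}
\del_tn^k=\Pi_kF(n^k,\ba),\qquad n^k(0)=n_0 .
\end{align*}
By Theorem \ref{Th_energy},
\begin{align}\label{gronwall}
\frac d{dt}\|n^k\|_s^2=2\big(F(n^k,\ba),n^k\big)_s\leq C|\ba|\,(1+\|n^k\|_s)^2,
\end{align}
with $C$ depending on a bound for $\|n^k\|_{s-2}$.

Suppose that the $n^k$ are bounded in $H^s_*$ on $[0,T]$. Then $F(n^k,\ba)$ is bounded in $H^{s-1}_*$. For $h\in V_l$ and $k\geq l$,
\begin{align}\label{weak}
\big(n^k(t)-n_0,h\big)_s=\ell_h\Big(\int_0^tF(n^k,\ba)\,dt'\Big).
\end{align}
The left hand side is therefore Lipschitz in $t$, uniformly in $k$. Along a subsequence, $n^k(t)\to n(t)$ weakly in $H^s_*$, and hence strongly in $H^{s-2}_*\subset H^3(\OM)$, uniformly in $t$. It follows that $F(n^k,\ba)\to F(n,\ba)$ in $L^2$, so the integral in \eqref{weak} converges weakly in $H^{s-1}_*$. Lemma \ref{lem_test} now gives $n(t)=n_0+\int_0^tF(n,\ba)\,dt'$.

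For $s=21$ and $|\ba|<\epsilon$, with $\epsilon$ small, \eqref{gronwall} provides the required bound on $[0,1]$. We obtain a solution $n_\ba$, bounded in $H^{21}_*$ uniformly in $t$ and $\ba$.

\medskip\noindent\underline{Step II (Regularity).} Let $s\geq23$ be odd, and assume that $\|n_\ba(t)\|_{s-2}\leq M$ for all $t\in[0,1]$ and $|\ba|<\epsilon$. Consider the approximations of Step I for this $s$. Let $T_k\leq1$ be the largest time up to which $\|n^k\|_{s-2}\leq M+1$. On $[0,T_k]$, the inequality \eqref{gronwall} bounds $\|n^k\|_s$ independently of $k$ and $\ba$.

Keep $n^k$ constant after $T_k$, and pass to a subsequence with $T_k\to T$. As in Step I, a further subsequence converges in $H^{s-2}_*$, uniformly in $t$, and its limit solves \eqref{evolution} on $[0,T]$. By uniqueness, the limit equals $n_\ba$ there. Hence $\|n^k(T_k)\|_{s-2}<M+1$ for large $k$, which forces $T_k=1$. Thus $n_\ba$ is uniformly bounded in $H^s_*$.

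By induction, $n_\ba$ is uniformly bounded in every $H^k(\OM)$. The equation then gives the smoothness in $t$ and the estimate \eqref{closeness}. After decreasing $\epsilon$, we have $n_\ba>0$.

\medskip\noindent\underline{Step III (Dependence on the parameters).} Corollary \ref{cor_L2} and Gronwall's inequality give $\|n_{\ba+\bb}-n_\ba\|_{L^2}\leq C|\bb|$. By interpolation with the bounds of Step II,
\[
\|n_{\ba+\bb}-n_\ba\|_{H^k}\leq C_k|\bb|^{3/4}\qquad\text{for every }k.
\]
Let $d=n_{\ba+\bb}-2n_\ba+n_{\ba-\bb}$. Taylor's formula for the polynomial $F:H^3\times\CA\to L^2$ yields
\begin{align*}
\|\del_td-d_nF(n_\ba,\ba)\,d\|_{L^2}\leq C|\bb|^{3/2}.
\end{align*}
Using Corollary \ref{cor_L2} again, we get $\|d\|_{L^2}\leq C|\bb|^{3/2}$. A continuous map whose second differences obey this bound is locally of class $C^{1,1/2}$. Finally, \eqref{closeness} gives $n_\ba(1)=n_0+F(n_0,\ba)+O(|\ba|^2)$. This completes the proof of Proposition \ref{prop_existence}.

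\subsection{The deformations are not isometric}

By Proposition \ref{prop_reduction}(ii), the billiard of each $n_\ba(t)$ is conjugate to that of $n_0$. Choose $m$ so that the number in \eqref{rank} is at least $N+3$. Restrict $\ba$ to a subspace of dimension $N+3$ on which $F(n_0,\cdot)$ is injective. On a small ball $\mathcal B$ about the origin of this subspace, the map $\ba\mapsto n_\ba(1)$ is a bi-Lipschitz embedding into $L^2(\OM)$. By \eqref{closeness}, we may assume that its image lies in the given neighborhood of $n_0$.

An isometry between two conformal metrics on the disc is a M\"obius map, possibly composed with complex conjugation. Thus each isometry class is an orbit of a three dimensional Lie group, and it has Hausdorff dimension at most three in $L^2(\OM)$. Consider the functionals
\begin{align*}
\mathcal M(n)=\int_{\OM^k}\ \prod_{i<j}\Big|\frac{z_i-z_j}{1-\ol{z_j}z_i}\Big|^{e_{ij}}\ \prod_{i=1}^kn(z_i)\,dx_i\,dy_i,
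\end{align*}
for all integers $k\geq1$ and $e_{ij}\geq0$. They are continuous polynomials on $L^2(\OM)$, and they are constant on isometry classes.

They also separate the classes. Indeed, they determine the distribution, under the measure $n\,dx\,dy$, of the matrix of hyperbolic distances between $k$ points. By Gromov's reconstruction theorem \cite[Chapter $3\frac12$]{gromov}, these distributions determine a complete separable metric space with a finite measure of full support, up to a measure preserving isometry.

Let $r$ be the largest dimension, over the points of $\mathcal B$, of the span of the differentials of the $C^1$ functions $\ba\mapsto\mathcal M(n_\ba(1))$. Near a point where it is attained, choose $r$ of these functions with independent differentials. Their common level set through this point is locally a connected manifold of dimension $N+3-r$. By the maximality of $r$, every $\mathcal M$ is constant on it. This manifold is therefore mapped into a single isometry class, and $N+3-r\leq3$.

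Hence $r\geq N$, and the chosen functions separate the points of some $N$-dimensional disc in $\mathcal B$. The corresponding metrics $n_\ba(1)$ are pairwise non-isometric. Theorem \ref{Th_main} is proved. \qed

\section{An explicit example}\label{sec:example}

We illustrate the construction for Euclidean tables and $m=3$. In the coordinate of the table itself we have $n=1$, and \eqref{system_j} gives $u_1=h-\ol z\,u_3'$, with $u_3$ and $h$ holomorphic. Then $f=\re(h'-\ol z\,u_3'')$. By Theorem \ref{Th_linear}, every smooth, bounded, simply connected planar domain thus has at least six independent biharmonic functions which integrate to zero over all its periodic broken rays.

In the unit disc, take
\begin{align*}
u_3=z-z^5,\qquad u_1=5z^4\ol z-\ol z-4z^3 .
\end{align*}
Then $\dba u_1+\del u_3=0$. On $\Gamma$ we have $\ol z^3u_3=\ol z^2-z^2$ and $\ol zu_1=z^2-\ol z^2$, so \eqref{system} holds. In polar coordinates, $f=4(5r^4-3r^2)\cos2\theta$. For small $t$, the corresponding solution of \eqref{evolution} and its Gaussian curvature are
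\begin{align*}
n(t)=1-8t\,(5r^4-3r^2)\cos2\theta+O(t^2),\qquad K(t)=240\,t\,r^2\cos2\theta+O(t^2).
\end{align*}
For small $t\neq0$ the curvature changes sign. Yet the billiard is conjugate to the circular one, and every periodic broken ray has the length of the regular polygon from which it came.

\section{Conclusion}\label{sec:conclusion}

We related the length preserving deformations of a billiard to a triangular system of Riemann--Hilbert problems for the angular modes of the transport equation. On the disc, each of these problems is solvable for every right hand side, and the solutions outnumber the polynomial first integrals. The estimates of Section \ref{sec:estimates} turn each solution into an exact smooth deformation. As a result, neither the lengths of the periodic rays nor the conjugacy class of the billiard determines the refractive index in a smooth simply connected table.

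The deformations do not preserve flatness in general. They say nothing about rigidity among Euclidean tables, and we make no claim about the spectrum of the Laplacian.

\appendix

\section{Proof of Proposition \ref{prop_reduction}}\label{app:conjugacy}

Over $\Gamma$, the reflection acts by $z\zeta\mapsto-\ol{z\zeta}$, and $u_j\zeta^j=(\ol z^ju_j)(z\zeta)^j$. Since $j$ is odd and $\ol z^ju_j$ is purely imaginary, the reflection replaces this term by its complex conjugate. Thus $u\circ\CR=u$ for all the covectors over $\Gamma$. The equation \eqref{transport} is the restriction of \eqref{Lax} to $\Sigma_n$. The integral of $f$ over a broken ray is then the increment of $u$ between its ends, which proves (i).

For (ii), let $X_u=\del_\xi u\cdot\nabla-\nabla u\cdot\del_\xi$ be the Hamiltonian field of $u$. By \eqref{Lax} and \eqref{continuity},
\[
(\del_t+X_u)H=-\del_tn-\{H,u\}=0\qquad\text{on }\mathcal S:=\{(t,z,\xi):H=0\}.
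\]
So $\del_t+X_u$ is tangent to $\mathcal S$. We correct it to be tangent to the lateral boundary as well.

Use the canonical polar coordinates $(r,\theta,p_r,p_\theta)$. On $r=1$ the polynomial $u$ is even in $p_r$, so $\del_{p_r}u=2\sigma p_r$ for a polynomial $\sigma$ which is even in $p_r$. Extend $\sigma$ smoothly to $\ol\OM$, set $\tilde u=u-\sigma H$, and let $Y=X_{\tilde u}$. On $\mathcal S$ we have $Y=X_u-\sigma X_H$. Hence $\del_t+Y$ is tangent to $\mathcal S$, and $Yr=0$ over $\Gamma$. Its flow defines diffeomorphisms $\Psi_t:\Sigma_{n(0)}\to\Sigma_{n(t)}$.

Over $\Gamma$, the components $Y\theta=\del_{p_\theta}\tilde u$ and $Yp_\theta=-\del_\theta\tilde u$ are even in $p_r$. The functions $(t,\theta,p_\theta)$ are local coordinates on the lateral boundary of $\mathcal S$ where $p_r\neq0$. Thus $\del_t+Y$ is invariant under $\CR$ there, and by continuity on the whole lateral boundary. This gives $\Psi_t\circ\CR=\CR\circ\Psi_t$.

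Since $d\alpha(Y,\cdot)=-d\tilde u$, Cartan's formula yields $\Psi_t^*\alpha=\alpha+d\beta_t$, where
\begin{align*}
\beta_t=\int_0^t\big(\xi\cdot\del_\xi\tilde u-\tilde u\big)\circ\Psi_{t'}\,dt' .
\end{align*}
The integrand is invariant under $\CR$, so \eqref{conjugacy} holds. Finally, $\Psi_t$ preserves $d\alpha$, and therefore it maps $X$ to a multiple of $X$. The multiple never vanishes and equals one at $t=0$, so it is positive. \qed

\section{A Pompeiu formula for the reflecting boundary condition}\label{app:pompeiu}

For an integer $j\geq0$, consider the Riemann--Hilbert problem
\begin{align}\label{RH}
\dba v=f\quad\text{in }\OM,\qquad \re(\ol z^{\,j}v)=0\quad\text{on }\Gamma .
\end{align}
When $f=0$, a comparison of the Fourier coefficients on $\Gamma$ shows that the solutions are the polynomials $\sum_{l=0}^{2j}c_lz^l$ with $c_{2j-l}=-\ol{c_l}$. They form the real space $\CA_j$, of dimension $2j+1$. For smooth $f$, a solution is given by the classical formula \cite{vekua}
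\begin{align}\label{vekua}
v(z)=-\frac1\pi\int_\OM\left(\frac{f(w)}{w-z}+\frac{z^{2j+1}\ol{f(w)}}{1-z\ol w}\right)dA(w).
\end{align}
Indeed, the first term is the Pompeiu integral and the second is holomorphic. On $\Gamma$, after multiplication by $\ol z^j$, the second term is minus the conjugate of the first. We let $\CT_jf$ be the solution of \eqref{RH} which is orthogonal to $\CA_j$ for the real inner product of $L^2(\OM)$.

\begin{prop}\label{prop_pompeiu}
For each $k\geq0$, the operator $\CT_j:H^k(\OM)\to H^{k+1}(\OM)$ is bounded. Moreover, if $g\in C^\infty(\ol\OM)$ and $\re(\ol z^{\,j+2}g)=0$ on $\Gamma$, then $\|\CT_j\del g\|_{L^2}\leq C\|g\|_{L^2}$.
\end{prop}

\begin{proof}
Both kernels in \eqref{vekua} are bounded by $1/|z-w|$, so $\|v\|_{L^2}\leq C\|f\|_{L^2}$. In the interior, the $H^{k+1}$ estimate follows from the ellipticity of $\dba$. Near $\Gamma$, the function $\re(z^{-j}v)$ has zero boundary values, and its Laplacian is $4\re\del(z^{-j}f)\in H^{k-1}$. It is therefore bounded in $H^{k+1}$. The equation then expresses the gradient of $\im(z^{-j}v)$ in terms of that of $\re(z^{-j}v)$ and of $f$. This proves the first claim.

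For the second, let $\psi=\i\,\CT_{j+1}(-\i g)$. Then $\dba\psi=g$, $\|\psi\|_{H^1}\leq C\|g\|_{L^2}$, and $\ol z^{\,j+1}\psi$ is real on $\Gamma$. So is its angular derivative
\begin{align*}
\del_\theta(\ol z^{\,j+1}\psi)=\i\left(\ol z^{\,j}v_0-\ol z^{\,j+2}g\right),\qquad v_0:=\del\psi-(j+1)\ol z\psi .
\end{align*}
By the assumption on $g$, we get $\re(\ol z^jv_0)=0$ on $\Gamma$. Also $\dba v_0=\del g-(j+1)(\psi+\ol zg)$. Thus $v_0+(j+1)\CT_j(\psi+\ol zg)$ solves \eqref{RH} with $f=\del g$, and its $L^2$ norm is at most $C\|g\|_{L^2}$. Since $\CT_j\del g$ is the solution of least norm, the claim follows.
\end{proof}

\end{document}
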